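\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\ }

\title{The isoperimetric constant of random groups\\ up to the point of collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a random group with $m$ generators and $N$ reduced relators of length $\ell$. We prove that its isoperimetric constant is asymptotic to $2\log_{2m-1}(N_c/N)$ whenever $N=o(N_c)$, where $N_c$ is an explicit constant times $(2m-1)^{\ell/2}\ell^{-4}$. This extends Ollivier's inequality from fixed densities to the whole range in which the group is infinite hyperbolic with overwhelming probability.

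We also obtain the sharp form of Gromov's phase transition at density $1/2$: the group is infinite for $N\leq(1-\eps)N_c$ and has order at most two for $N\geq(1+\eps)N_c$.
\end{abstract}

\section*{Statements}

Fix $m\geq2$ generators and put $q=2m-1$. In Gromov's density model~\cite{Gro93}, a random group is presented by $N=q^{d\ell}$ reduced words of length $\ell$, drawn independently and uniformly. We allow $N$, and so the density $d$, to depend on $\ell$ in any way. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability tends to $1$ as $\ell\to\infty$. The faces of a van Kampen diagram $D$ read the cyclic reductions of the relators. We write $\abs D$ for their number and $\abs{\partial D}$ for the boundary length.

Gromov proved that w.o.p.\ the group is infinite hyperbolic for fixed $d<1/2$ and has order at most two for fixed $d>1/2$ (see also~\cite{Oll04}). Here are the two best refinements known to us. The first is due to Ollivier~\cite{Oll07}. The second is due to Duchin, Jankiewicz, Kilmer, Leli\`evre, Mackay and S\'anchez~\cite{DJK16}, whose proof of collapse follows an argument of Kozma.

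\begin{thm}\label{known}
(i) For fixed $d<1/2$ and $\eps>0$, w.o.p.\ all reduced diagrams satisfy $\abs{\partial D}\geq(1-2d-\eps)\,\ell\abs D$.

(ii) W.o.p.\ the group is infinite hyperbolic if $d\leq\frac12-10^5(\log_q\ell/\ell)^{1/3}$, and has order at most two if $N\geq q^{\ell/2}\ell^{-1/4}\log_q\ell$.
\end{thm}

The error $\eps\ell$ makes (i) empty as $d\to1/2$, and the two ranges in (ii) are separated by a factor larger than $\exp(\ell^{2/3})$ in $N$. Our main result is a form of (i) which stays sharp up to the transition. Let $I_0,I_1$ be the modified Bessel functions, and set
\[
\kappa=\min_{y>0}\frac{I_1(y)}{y^3}\approx\frac1{6.94},\qquad
N_c=\frac{q(q+1)^2}{\kappa\,(q-1)^3}\;\frac{q^{\ell/2}}{\ell^4},
\]
\[
\beta=2\log_q(N_c/N)=(1-2d)\,\ell-8\log_q\ell+O(1).
\]

\begin{thm}\label{main}
Suppose that $N/N_c\to0$ and let $\eps>0$. With overwhelming probability, all reduced van Kampen diagrams satisfy
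\[
\abs{\partial D}\geq(1-\eps)\,\beta\abs D .
\]
More precisely, w.o.p.\ the infimum of $\abs{\partial D}/\abs D$ over reduced diagrams differs from $\beta$ by at most $C\log\ell$, where $C$ depends only on $m$. If $\beta\leq\log^2\ell$, it differs from $\beta$ by at most $\eps$.
\end{thm}

Thus the error $\eps\ell$ becomes $O(\log\ell)$ at every density, and $\eps$ near the transition. The same methods locate the transition, and show that the assumption $N/N_c\to0$ cannot be removed.

\begin{thm}\label{threshold}
Let $\eps>0$.
\begin{enumerate}
\item[(i)] If $N/N_c\to0$, w.o.p.\ the group is infinite, torsion-free and hyperbolic.
\item[(ii)] If $N\leq(1-\eps)N_c$, w.o.p.\ the group is infinite. If moreover $N\geq\eps N_c$, it contains $\Z^2$ with probability bounded away from $0$.
\item[(iii)] If $N\geq(1+\eps)N_c$, w.o.p.\ the group has order at most two.
\end{enumerate}
\end{thm}

The authors of~\cite{DJK16} hoped for a function $g$ and constants $c_1<c_2$ such that $c_1q^{\ell/2}/g(\ell)$ relators give an infinite hyperbolic group and $c_2q^{\ell/2}/g(\ell)$ relators give collapse. The right scale is $g(\ell)=\ell^4$. For infiniteness the two constants can be taken arbitrarily close, whereas no $c_1>0$ gives hyperbolicity w.o.p.

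The number $N_c$ is where large spheres made of \emph{distinct} relators begin to appear. Luria and Peled~\cite{LP18} found the corresponding value for random $2$-complexes and conjectured that it is the threshold for simple connectivity. Our proof of (iii) follows their strategy. The main difficulty is to show that diagrams in which relators are repeated do no better. We cut such a diagram into patterns without repetition, and combine the descriptions of these patterns by a prediction method from learning theory~\cite{FSSW97}.

We do not know what happens for $N\sim N_c$, nor whether the error $\eps$ in Theorem~\ref{main} is valid for all $\beta$. The value of $N_c$ refers to reduced words, as in~\cite{Oll07,DJK16}; we make no claim for the model with cyclically reduced words.

\section*{Proof of Theorem~\ref{main}}

This section proves the lower bounds, first for diagrams with at most $\ell^6$ faces and then for all. The diagrams showing sharpness are built in the next section. We write $\Lambda=\log\ell$, and $C$ denotes constants depending only on $m$.

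From now on relators are replaced by their cyclic reductions. A cyclically reduced word of length $b=\ell-2i<\ell$ comes from $(q-1)q^{i-1}$ reduced words of length $\ell$. So the expected number of relators equal to it is $\rho q^{-b/2}$, where
\[
\rho=\frac{q-1}{q+1}Nq^{-\ell/2}=\rho_c\,\ell^{-4}q^{-\beta/2},\qquad \rho_c=\frac{q(q+1)}{\kappa(q-1)^2}.
\]
For $b=\ell$ there is an extra factor $q/(q-1)$. We will need room for a few more relators. Put $h(\ell)=2$ and $h(b)=0$ for $b>\ell$. For $b<\ell$, put $h(b)=1+1/\ell$ if $b\equiv\ell\pmod2$ and $h(b)=1/\ell$ otherwise. A family of independent random cyclically reduced words is \emph{admissible} if the expected number of its members equal to $w$ is at most
\[
p(w)=\rho\,h(\abs w)\,q^{-\abs w/2}.
\]
The expected number of tuples of distinct members equal to $(w_1,\dots,w_t)$ is then at most $\prod p(w_i)$. In this section the relators form any admissible family, and $\beta\geq0$.

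It is enough to consider diagrams which are discs. An \emph{arc} is a maximal path whose inner vertices have degree two; a disc with $n$ faces has at most $3n$ arcs. We view a relator as a circle, whose edges we call \emph{positions}. The two sides of an internal edge of $D$ are copies of two positions, called \emph{partners} at that edge. They are distinct when $D$ is reduced. The \emph{multiplicity} $\mu$ of a relator, or of any part of it, is the number of faces bearing this relator.

\paragraph{A logarithmic error.}
A \emph{tie} is the requirement that two given intervals of positions carry the same word, or inverse words.

\begin{lem}\label{ties}
W.o.p.\ the following holds. If $t\leq\ell^6$ distinct relators $r_1,\dots,r_t$ satisfy $a$ ties, and these ties divide their positions into $c$ equivalence classes, then
\[
c\geq\tfrac12\sum(\abs{r_i}+\beta)-C(t+a)\Lambda .
\]
\end{lem}

\begin{proof}
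There are at most $\ell^{t+16a}$ choices of lengths and ties, and then at most $2^tq^c$ choices of reduced words. Each occurs with probability at most $\prod q^{-(\abs{r_i}+\beta)/2}$. For large $C$, the violations have total probability at most $\sum_{t\geq1,a\geq0}\ell^{-t-a}$.
\end{proof}

As in~\cite{Oll04}, we apply this to the relators in order of decreasing multiplicity. The gain comes from recording the arcs of only two faces for each relator.

\begin{prop}\label{crude}
W.o.p., every reduced disc $D$ with $n\leq\ell^6$ faces satisfies
\[
\abs{\partial D}\geq(\beta-C\Lambda)\,n .
\]
If $\abs{\partial D}\leq\Lambda^2n$, there are moreover disjoint pairs of positions, called \emph{twins}, such that all but $C\Lambda^3n$ edges of $D$ have twins on their two sides.
\end{prop}

\begin{proof}
For each relator in $D$, choose two of its faces independently and uniformly. For $i\geq1$, apply Lemma~\ref{ties} to the $t_i$ relators with $\mu\geq i$, and to the $a_i$ ties between them given by arcs of the chosen faces. Let $c_i$ be the number of classes. We have $\sum t_i=n$ and $\E\sum a_i\leq12n$.

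Order the positions by decreasing multiplicity. A position whose partner in the first chosen face is earlier is not the first of its class. Let $\omega$ be a function such that the numbers $i\omega(i)-(i-1)\omega(i-1)$ lie in $[0,1]$. Sum the inequalities with these weights and take expectations. If $\mu_e^+\geq\mu_e^-$ are the multiplicities on the two sides of an edge $e$, the sum of the $c_i$ is bounded by $\sum_e\omega(\mu_e^+)$, and we get
\[
\sum_{e\text{ internal}}\bigl(\omega(\mu_e^-)-\omega(\mu_e^+)\bigr)+\beta\sum_{f\text{ face}}\omega(\mu(f))\leq\abs{\partial D}+C\Lambda n .
\]
Taking $\omega=1$ proves the first claim. If $\abs{\partial D}\leq\Lambda^2n$, taking $\omega(i)=1-(\log i)/(7\Lambda)$ gives
\begin{equation}\label{mismatch}
\sum_{e\text{ internal}}\log(\mu_e^+/\mu_e^-)\leq C\Lambda^3n .
\end{equation}

Let $s_1,s_2$ be the partners of a position $s$ in the two chosen faces, where the boundary counts as a partner of multiplicity $0$. Write $c_i$ as the sum over positions of the inverse size of their class. Then $s$ contributes to $\sum c_i$ at most
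\[
\mu(s)\left(\tfrac12-\tfrac16\,\mathbf 1_{s_1\neq s_2}\right)+(\mu(s)-\mu(s_1))^++(\mu(s)-\mu(s_2))^+ .
\]
By~\eqref{mismatch} and the bound on $\abs{\partial D}$, the last two terms have total expectation $O(\Lambda^3n)$. Lemma~\ref{ties} therefore gives $\sum_s\mu(s)\Pr(s_1\neq s_2)\leq C\Lambda^3n$. Choose for each $s$ a most frequent partner. At most $\mu(s)\Pr(s_1\neq s_2)$ copies of $s$ have another partner. Call two positions twins if each has chosen the other.
\end{proof}

\paragraph{Counting planar graphs.}
We use the formula for Kontsevich's volumes in genus zero. Let $M$ range over trivalent maps on the oriented sphere with $n\geq3$ numbered faces. Let $x$ be the vector of edge lengths and $b$ that of face perimeters. Then for any $F\geq0$,
\begin{equation}\label{volume}
\sum_M\int_{\R_+^{3n-6}}F(b)\,dx=\frac{(n-3)!}2\,[y^{2n-6}]\int_{\R_+^n}F(b)\prod_iI_0(b_iy)\,db ,
\end{equation}
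where $[y^k]$ extracts a coefficient. This is the top-degree part of the exact enumeration in~\cite[Theorem~2.3]{BGM22}, itself equivalent to Tutte's slicings formula; see also~\cite{Nor10}. Note that $\int_0^1bI_0(by)\,db=I_1(y)/y$.

A \emph{labelling} of a graph puts reduced words on its edges, without cancellation at the vertices. There are $(q+1)q(q-1)$ choices for the letters leaving a trivalent vertex. There are $q^{x-1}/(q+1)+O(1)$ reduced words of length $x$ with given first and last letters. So a trivalent graph with $v$ vertices and edge lengths $x_i$ has
\begin{equation}\label{labellings}
q^{\sum x_i}\,(\kappa\rho_c)^{-v/2}\prod\bigl(1+O(q^{-x_i})\bigr)
\end{equation}
labellings.

A \emph{block} is a labelled connected ribbon graph of genus zero with $v$ trivalent vertices and $u\geq1$ univalent vertices, its \emph{tips}. Edges ending at a tip may carry the empty word, and some of them may be declared \emph{void}, meaning that they are required to do so. The boundary consists of \emph{inner faces}, which meet no tip, and of $u$ paths from tip to tip. Each of these must have at most $\ell$ letters. The \emph{weight} of the block is
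\[
q^{-\sum x_i}\prod_{f\text{ inner}}\frac{2\,b_f\,h(b_f)}{\ell}.
\]

\begin{lem}\label{blocks}
Uniformly for $v\leq\sqrt\ell$, the blocks with given $v,u$ and with $e$ non-void edges have total weight at most $\ell^e\,(\rho_c^{-1}+o(1))^{v/2}\,(v+2)^{Cu}$.
\end{lem}

\begin{proof}
The upper bound in~\eqref{labellings} holds up to a factor $C^u$. Fix the parities of the $e$ lengths. Replace the successive integers $x$ of a given parity by successive intervals of $\R_+$ of length $2(1+Cq^{-x})$. This turns the sum over lengths into $2^{-e}$ times an integral. Each interval stays at bounded distance from its integer, so perimeters move by $O(v+1)=o(\ell)$.

Since some face is not inner, the parities of the inner faces are independent linear forms in those of the edges. Averaging over the $2^e$ parities therefore cancels the factor $2$ of each inner face, up to $1+O(1/\ell)$. Now divide lengths by $\ell$. It remains to show that
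\[
\sum_{\text{graphs}}\int\prod_{f\text{ inner}}\psi(b_f)\,dx\leq(\kappa+o(1))^{v/2}(v+2)^{Cu},
\]
where $\psi$ is bounded, is supported in $[0,2]$ and tends almost everywhere to $b\,\mathbf 1_{b\leq1}$. In this integral the other faces have total perimeter at most $Cu$.

Attach a loop at each tip, and let the loops and void edges take any length in $[0,1]$. We get a trivalent map with $n=(v+u)/2+2$ faces, of which $k\geq n-2u$ are inner. The others still have total perimeter $O(u)$. Automorphisms act freely on the tips, so there are at least $k!/u$ ways to number the inner faces. The numbered map determines the original graph up to $C^u$ choices. Bound the coefficient in~\eqref{volume} by evaluating at the $y$ which defines $\kappa$, and use $I_0(z)\leq e^z$ for the faces which are not inner. The sum is at most
\[
C^u\,\frac{(n-3)!}{k!}\,y^{-2n}\Bigl(\int\psi(b)I_0(by)\,db\Bigr)^k\leq(v+2)^{Cu}(\kappa+o(1))^{v/2}.\qedhere
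\]
\end{proof}

To \emph{cut} a ribbon graph, we detach an edge from one of its trivalent ends and leave a void edge in its place. This creates two tips and preserves the number of non-void edges.

An \emph{obstruction} is a labelled connected ribbon graph, trivalent or a circle, orientable or not, with two properties. Its boundary components read distinct relators, at most $\ell^{1/4}$ in number. The closed surface obtained by capping them has Euler characteristic $\chi\geq0$.

\begin{lem}\label{obstr}
The expected number of obstructions with $t$ faces is at most
\[
\bigl((1+o(1))N/N_c\bigr)^t\,e^{C\sqrt t\log2t}.
\]
\end{lem}

\begin{proof}
Circles contribute $O((\rho\ell)^t)$ with $t\leq2$. Otherwise there are $v=2(t-\chi)$ vertices and at most $3t$ edges. A face of perimeter $b$ can be read in $2b$ ways. So the expectation is at most $(\rho\ell)^t$ times the total weight of the labelled graphs, all faces being counted as inner.

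These graphs have no $K_8$ minor. By~\cite{AST90}, removing $O(\sqrt v)$ vertices leaves parts with at most $2v/3$ vertices. Repeat this on the parts of positive genus, of which there are at most two at each stage. We cut the graph into blocks using at least one cut and at most $O(\sqrt t)$. There are $e^{O(\sqrt t\log2t)}$ choices for the parameters of the blocks and for their gluing. Lemma~\ref{blocks} concludes, as $\rho\ell^4/\rho_c=N/N_c$.
\end{proof}

\paragraph{The sharp constant.}
We come to the central statement.

\begin{prop}\label{fine}
Let $0\leq\beta\leq\Lambda^2$ and $\eps>0$. W.o.p., either there is an obstruction, or every reduced disc $D$ with $n\leq\ell^6$ faces satisfies $\abs{\partial D}\geq(\beta-\eps)\,n$.
\end{prop}

A \emph{name} is a triple of positive integers, and a \emph{coordinate} is a name followed by an integer in $[1,\ell]$. When words are given distinct names, their positions become coordinates. The value of a coordinate is its letter; for a first letter it also includes the length of the word. A \emph{pattern} assigns values to finitely many coordinates. The next lemma is a case of the ``specialists'' bound of Freund, Schapire, Singer and Warmuth~\cite{FSSW97}.

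\begin{lem}\label{predict}
Let $\pi$ be a measure of mass at most $1$ on patterns. There is a rule which reads named words in lexicographic order of coordinates, and gives before each coordinate $s$ a probability distribution for its value, with the following property. If $e^{-\gamma_s}$ is the probability given to the true value, then every pattern $\sigma$ occurring in the words satisfies $\sum_{s\in\sigma}\gamma_s\leq-\log\pi(\sigma)$.
\end{lem}

\begin{proof}
Start with the masses $\pi(\sigma)$. At $s$, consider the patterns defined at $s$, and give each value the share of their mass which predicts it. (If they have no mass, use any fixed distribution.) Then multiply the masses of the correct ones by $e^{\gamma_s}$, and those of the wrong ones by $0$. The total mass never increases, and $\sigma$ ends with mass $\pi(\sigma)\exp\sum_{s\in\sigma}\gamma_s$.
\end{proof}

We will define $\pi$ by a scheme, independent of $D$, for describing patterns through successive choices. A choice made with probability $x$ \emph{costs} $-\log x$, so that $-\log\pi(\sigma)$ is at most the cost of any description of $\sigma$.

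\begin{proof}[Proof of Proposition~\ref{fine}]
The expected number of relators shorter than $\beta$ is $O(\ell^{-4})$, so we can take $n\geq2$. We assume that there is no obstruction and that $\abs{\partial D}\leq\Lambda^2n$, and take the twins given by Proposition~\ref{crude}. Steps 1 to 6 cover the relators of $D$ by cheap patterns, and Step 7 shows that this is not possible too cheaply. All estimates are uniform in $D$.

\step{Step 1: rounding the multiplicities.}
Call a vertex $x$ of a relator \emph{smooth} if the two positions at $x$ have twins, both identifications send $x$ to the same vertex $x'$, and neither $x$ nor $x'$ is the starting point of a relator. The other vertices divide the relators into \emph{runs}. A run is either a single position without twin, or the twin of another run. Each copy of a non-smooth vertex has degree at least $3$, or is the starting point of a face, or touches an edge whose sides are not twins. Hence $\sum_I\mu(I)\leq C\Lambda^3n$, where $I$ ranges over runs.

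In each pair of twin runs, give the sign $-$ to one of least multiplicity. Give the sign $+$ to all other runs. Then $0\leq\sum_s\pm\mu(s)\leq C\Lambda^3n$.

Let $\eta=\Lambda^{-6}$ and let $U,U'$ be independent and uniform in $[0,1]$. Round $\mu$ up to the grid $e^{\eta(\Z+U)}$, add $U'$, and call the integer part $\tilde\mu$. This is a nondecreasing function of $\mu$ with at most $C\Lambda^7$ values. It satisfies $\mu\leq\tilde\mu\leq3\mu$ and $\E\tilde\mu=\mu\,(e^\eta-1)/\eta$. Relators with the same $\tilde\mu$ form a \emph{class}, and we number the classes so that $\tilde\mu_1>\tilde\mu_2>\cdots$. Put $\Delta=\tilde\mu-\mu$.

Let $Z$ count the edges of $D$ whose sides are twins of different classes. Multiplicities $\mu\geq\mu'$ are separated with probability at most $(\mu-\mu')/(\eta\mu')$, so $\E Z\leq C\Lambda^9n$. Comparing with the expectation, we can fix $U,U'$ so that
\begin{equation}\label{rounding}
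\sum_s\pm\Delta(s)+\Lambda^2\sum_I\Delta(I)+\Lambda^{-10}Z\leq Cn/\Lambda .
\end{equation}
The first sum is at least $-C\Lambda^3n$, because $\sum\pm\tilde\mu(s)\geq0$. Thus $Z\leq C\Lambda^{13}n$.

\step{Step 2: dividing the diagram.}
Mark each pair of twins of the same class, and each remaining position, independently with probability $\Lambda^{-16}$. The mark is a point one third of the way along the position, and twins receive corresponding points. The marks divide the relators into \emph{segments}. An unmarked relator is one segment, and a position belongs to the segment containing its midpoint.

A \emph{bridge} is a point of $D$ where the two marks of a pair face each other. Any other copy of a mark is a \emph{defect}. Put $\delta=n/\Lambda^3$. We can fix the marks so that there are $O(\delta)$ defects and all segments have length at most $\Lambda^{18}$.

By repeated use of the Lipton--Tarjan theorem~\cite{LT79}, a planar graph with $V$ vertices falls into parts of size at most $k$ after removal of $O(V/\sqrt k)$ vertices. Subdivide the arcs of $D$ at the defects, expand vertices of higher degree into trivalent trees, and take $k=\Lambda^{40}$. This partitions the arcs into \emph{patches} of $O(\Lambda^{40})$ arcs, in such a way that going round all the faces we change patch $O(n/\Lambda^{20})$ times. A copy of a segment is \emph{lost} if it does not lie in one patch. There are $O(\delta)$ lost copies, with $o(n)$ letters in all.

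Let $\mu_P(c)$ be the number of copies of the segment $c$ lying in the patch $P$. Write $c\sim c'$ if $c,c'$ are consecutive, or if they end on corresponding sides of the two marks of a pair. Their copies are then matched within patches, except at defects and lost copies. Therefore
\begin{equation}\label{variation}
\sum_P\sum_{c\sim c'}\abs{\mu_P(c)-\mu_P(c')}=O(\delta).
\end{equation}

Severing the $1$-skeleton of $D$ at the bridges leaves connected graphs, which we call \emph{clusters}. A cluster is \emph{clean} if it is a tree with two or three leaves, contains no defect and is bordered by no lost copy. Let $W$ be the sum of $\deg-2$ over the vertices of $D$ in clusters which are not clean, and put $Y=W+\delta$. By Euler's formula there are $2n-2-W$ clean tripods.

A non-clean cluster with $j$ leaves and first Betti number $b$ contributes $j+2b-2$ to $W$. This is positive and at least $j/2$, unless the cluster is one of $O(\delta)$ trees with $j\leq3$. So the non-clean clusters have $O(Y)$ arcs. They are bordered by at most $2W+O(\delta)$ copies of segments with ends, and by $O(Y)$ unmarked faces.

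The two or three segments around a clean cluster form a \emph{ring}. Each of them determines the next, through the pairing of the marks. They are distinct: otherwise they would all coincide, and the trivial loop around the tree would be a power of a nontrivial reduced loop in the bouquet of generators. So a segment lies in at most one ring, and the lengths of the segments determine the tree of the ring.

Take one tree for each ring, and glue these trees at common marks. We obtain a ribbon graph $\Gamma$ with vertices of degree $1$ and $3$, whose boundary runs once over each segment lying in a ring. No component is a circle, since there is no obstruction.

\step{Step 3: the patterns.}
For each patch $P$ and each $i\geq1$, let $\sigma=(P,i)$ consist of the segments with $\mu_P(c)\geq i$, if there are any. Each lost copy also gives a pattern, consisting of one segment. Every position $s$ lies in exactly $\mu(s)$ patterns. A pattern consists of whole relators and of \emph{fragments}, which are its maximal intervals in the other relators. By~\eqref{variation} there are $O(\delta)$ fragments in all.

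Let $\nu_P(c)$ count the copies of $c$ in $P$ which border non-clean clusters. The difference $\mu_P-\nu_P$ is constant on each ring. A ring is \emph{closed} in $(P,i)$ if $\nu_P(c)<i\leq\mu_P(c)$ for all its segments $c$. Segments of $(P,i)$ which are not in closed rings are \emph{loose}. A segment $c$ is loose for at most $\nu_P(c)$ values of $i$, plus the oscillation of $\mu_P$ on its ring. By~\eqref{variation} there are $O(Y)$ loose segments in all, and at most $2W+O(\delta)$ of them have ends.

Let $\Gamma_\sigma\subset\Gamma$ be the union of the trees of the closed rings. Say it has $v_\sigma$ trivalent vertices, $u_\sigma$ tips and $e_\sigma=(3v_\sigma+u_\sigma)/2$ edges. Each tip accounts for two ends of loose segments or fragments, so $\sum u_\sigma\leq2W+O(\delta)$. We also have $2n-O(Y)\leq\sum v_\sigma\leq2n-W$. Hence
\begin{equation}\label{edges}
\sum e_\sigma\leq3n-W/2+O(\delta).
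\end{equation}
The saving $W/2$ will pay for all the irregularities of $D$.

Cap the boundary components of the $\Gamma_\sigma$. Each whole relator without a loose segment is such a component, so there are at least $n-O(Y)$ of them. The closed surfaces thus have total Euler characteristic at least $n-O(Y)-\frac12\sum v_\sigma\geq-O(Y)$. A component without tips is not an obstruction, so it has $\chi\leq-1$ and $2-\chi\leq-3\chi$. Each of the $O(Y)$ other components has $2-\chi\leq6-3\chi$. So the total Euler genus $\sum(2-\chi)$ is $O(Y)$.

\step{Step 4: blocks and names.}
Let $k_1=(\log\Lambda)^4$. We first cut $\Gamma$ into connected \emph{cells}, each with at most $k_1$ trivalent vertices, by the rounding method of~\cite{KT02}.

By Lipton--Tarjan, we can group the clean tripods of $D$ by at most $k_1$, so that $O(n/\sqrt{k_1})$ arcs join different groups. For each group and each $i\geq1$, form the set of vertices of $\Gamma$ which have at least $i$ lifts in the group. A vertex $x$ with $z(x)$ clean lifts lies in $z(x)$ of these sets. Let $d_{xy}$ be the number of sets containing exactly one end of the edge $xy$. Starting from a lift of $x$ or $y$, the edge lifts to an arc within the same group, unless it leaves the group or meets a non-clean cluster. So $\sum d_{xy}=O(n/\sqrt{k_1}+Y)$.

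Order the sets at random and assign each vertex to the first set containing it. Cut the edge $xy$ at $x$ when its two ends are assigned differently. This has probability at most $d_{xy}/z(x)$, and $x$ lies in at most $z(x)$ graphs $\Gamma_\sigma$. So for some order, the $\Gamma_\sigma$ undergo $O(n/\sqrt{k_1}+Y)$ cuts in all. By the genus bound, only $O(Y)$ of the resulting pieces have positive genus, and we cut these at all their trivalent ends. The $\Gamma_\sigma$ are now divided into blocks, and the total number of tips is $O(T)$, where
\[
T=n/\sqrt{k_1}+k_1Y .
\]

Relators whose first positions lie on the same cell form a \emph{packet}. A relator whose first position is not on $\Gamma$ is a packet by itself. A packet has $O(k_1)$ members, all in one class. Number the $t_j$ packets of class $j$ in any way. The name of a relator consists of its class, the number of its packet, and its alphabetical rank in the packet. (Two equal relators would form an obstruction.)

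Say that $\sigma=(P,i)$ \emph{meets} a packet if it contains the first position of one of its members. The meeting is \emph{complete} if the cell is a block of $\sigma$ and all members are whole in $\sigma$. An incomplete meeting is caused by a loose segment, a fragment, a tip of $\Gamma_\sigma$ in the cell, or a piece of positive genus. So there are $O(Y)$ incomplete meetings, and $O(T)$ meetings in all. Since every first position $s$ lies in $\mu(s)\geq\tilde\mu(s)/3$ patterns, it follows that
\begin{equation}\label{packets}
\sum_j\tilde\mu_jt_j=O(T).
\end{equation}

Conversely, a packet of class $j$ has at most $\tilde\mu_j$ meetings, apart from $O(\delta)$ exceptions in total. Indeed, the segments of the rings which meet a cell are connected under $\sim$, and each ring meets at most four cells. So~\eqref{variation} bounds the sum, over cells and patches, of the oscillations of $\mu_P$.

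\step{Step 5: the cost.}
A patch has $O(\Lambda^{40})$ arcs. Hence $\sigma=(P,i)$ has $\Lambda^{O(1)}$ blocks, tips, loose segments and relators, and pointing to one of them costs $O(\log\Lambda)$. We describe $\sigma$ in five parts.

\begin{enumerate}
\item[(a)] \emph{The blocks.} For each block, give $v,u,e$, and then choose the block with probability proportional to its weight. By Lemma~\ref{blocks} this costs $\log q$ per letter, plus at most
\[
e\Lambda-\frac v2\bigl(\log\rho_c-o(1)\bigr)-\sum_{f\text{ inner}}\log\frac{2b_fh(b_f)}\ell+O(u\log\Lambda).
\]

\item[(b)] \emph{The loose segments.} Attach to a loose segment $c$ its $i$th non-clean copy in $P$ if $i\leq\nu_P(c)$, and a clean copy otherwise. Give the lengths of the loose segments, and the ties between them read off the arcs along these copies. Over all patterns this costs $O(Y\log\Lambda)$. Then give one letter for each equivalence class of positions, at cost $\log q$ each, plus $O(1)$ per segment.

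\item[(c)] \emph{The assembly.} Say how the loose segments and the paths from tip to tip are joined into whole relators and fragments. This costs $O(T\log\Lambda)$ in all.

\item[(d)] \emph{The starting points.} Give the starting point and direction of each whole relator, at cost $\log2\abs r$. With the corresponding term of (a), an inner face costs $\Lambda-\log h(\abs r)$. Each of the $O(T)$ other whole relators costs at most $\log4$ more than this. For each fragment, give its name, its place and the length of its relator, at cost $O(\Lambda)$.

\item[(e)] \emph{The names.} For each meeting, give the class $j$, the integer $\lceil\log_2t_j\rceil$ and the number of the packet, at cost $\log t_j+O(\log\Lambda)$. If the meeting is complete, point to the block; the members and their ranks are then known. Otherwise, list the whole members with their ranks, at cost $O(k_1\log\Lambda)$.
\end{enumerate}
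A lost copy costs $\log q$ per letter, plus $O(\Lambda)$.

Let us count the letters paid for in (a) and (b). For each patch $P$, order the segments by decreasing $\nu_P$, and their positions accordingly. Suppose that a position of a loose segment $c$ has an earlier partner in the attached copy, lying in a copy of $c'$ which is not lost. If the attached copy is not clean, then $\nu_P(c')\geq\nu_P(c)\geq i$. If it is clean, then $c'$ is in the ring of $c$ and $\mu_P(c')\geq\mu_P(c)\geq i$. In both cases $c'$ is a loose segment of $\sigma$, so the position is not paid for. In a closed ring we likewise pay for one of any two partners.

Thus each edge of $D$ is paid for at most once, apart from those on lost copies. The number of letters is at most $\frac12\bigl(\sum_r\mu(r)\abs r+\abs{\partial D}\bigr)+o(n)$. Put
\[
\Phi(r)=\tfrac12\abs r\log q-\log h(\abs r)+4\Lambda-\log\rho_c=-\log p(r)-\tfrac12\beta\log q .
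\]
We have $T\log\Lambda+\delta\Lambda=o(n+W\Lambda)$. Using~\eqref{edges} and~\eqref{packets}, the total cost is therefore at most
\begin{equation}\label{cost}
\sum_r\mu(r)\Phi(r)+\tfrac12\abs{\partial D}\log q+\sum_j\tilde\mu_j\log t_j!-\tfrac12W\Lambda+o(n+W\Lambda).
\end{equation}

\step{Step 6: from $\mu$ to $\tilde\mu$.}
For each run $I$ of sign $+$, add $\Delta(I)$ new patterns consisting of $I$. Each costs $\abs I\log q+O(\Lambda)$. Suppose $I$ has a twin $I'$. Each position of $I$ now lies in $\tilde\mu(I)\geq\tilde\mu(I')$ patterns, so at least $\Delta(I')$ of these miss its twin. Add the twin to $\Delta(I')$ of them.

Moving along $I$, keep each chosen pattern for as long as possible. A change is forced only by the end of a fragment. So we add at most $\sum\Delta(I')+O(\delta)$ intervals in all. Each is a copy of letters already in its pattern, and costs $O(\Lambda)$.

The number of new letters paid for is $\frac12\sum_s\Delta(s)+\frac12\sum_s\pm\Delta(s)$. By~\eqref{rounding}, the extra cost is at most $\sum_r\Delta(r)\Phi(r)+o(n)$. Now every position $s$ lies in $\tilde\mu(s)$ patterns. Summing Lemma~\ref{predict} over them, we get for every numbering of the packets
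\begin{equation}\label{upper}
\sum_s\tilde\mu(s)\gamma_s\leq\sum_r\tilde\mu(r)\Phi(r)+\tfrac12\abs{\partial D}\log q+\sum_j\tilde\mu_j\log t_j!-\tfrac12W\Lambda+o(n+W\Lambda).
\end{equation}

\step{Step 7: the first moment.}
A \emph{format} is a nonempty list of packets in order of class, recording only the class ($\leq C\Lambda^7$) and the size ($\leq\Lambda$) of each. Give a format with $t$ packets the weight $\Lambda^{-10t}$. These weights have sum $o(1)$. A format determines a list of names, and the rule of Lemma~\ref{predict} gives a measure $Q=\exp(-\sum\gamma_s)$ of mass at most $1$ on tuples of words with these names. By Markov's inequality, w.o.p.
\[
\sum_{\text{formats}}\ \sum_{\text{tuples of distinct relators}}\Lambda^{-10t}\,\frac{Q(r_1,r_2,\dots)}{\prod p(r_i)}\leq1 .
\]
This event does not depend on $D$.

Keep in this sum only the $t_1!\cdots t_j!$ terms given by the first $j$ classes of $D$ with all numberings of their packets. Let $\bar\gamma_s$ be the mean of $\gamma_s$ over numberings; note that $\gamma_s$ does not depend on later classes. The inequality of arithmetic and geometric means gives
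\[
\sum_{s\text{ of class}\leq j}\bar\gamma_s\geq-\sum_{r\text{ of class}\leq j}\log p(r)+\sum_{i\leq j}\bigl(\log t_i!-10\,t_i\log\Lambda\bigr).
\]
Multiply by $\tilde\mu_j-\tilde\mu_{j+1}$, with $\tilde\mu=0$ after the last class, and sum over $j$. Comparing with~\eqref{upper} and using~\eqref{packets}, we obtain
\[
\tfrac12\bigl(\beta n-\abs{\partial D}\bigr)\log q\leq-\tfrac12W\Lambda+o(n+W\Lambda)\leq o(n).\qedhere
\]
\end{proof}

\paragraph{Diagrams of any size.}
We use two local-global principles of Ollivier. They concern reduced diagrams, and need only that faces have perimeter at most $\ell$.
\begin{enumerate}
\item[(A)] Let $K\geq10^{10}$. If $\abs{\partial D}^2\geq2\cdot10^4\ell^2\abs D$ whenever $K^2/4\leq\abs D\leq480K^2$, then $\abs{\partial D}\geq\ell\abs D/(10^4K)$ whenever $\abs D\geq K^2$. This is \cite[Proposition~9]{Oll07}, after Papasoglu, in the form quoted in~\cite{DJK16}.
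\item[(B)] Suppose that $\abs{\partial D}\geq c\ell\abs D$ for all $D$, and that $\abs{\partial D}\geq\alpha\abs D$ whenever $\abs D\leq K$, where $K\geq3000/c^5$. Then $\abs{\partial D}\geq(\alpha-14\ell/\sqrt{Kc})\abs D$ for all $D$. This is Proposition~8 in the 2004 arXiv version of~\cite{Oll07}.
\end{enumerate}

\begin{lem}\label{global}
Let $\alpha\geq\eps>0$ and let $\ell$ be large in terms of $\eps$. Suppose that all reduced discs with at most $\ell^6$ faces satisfy $\abs{\partial D}\geq\alpha\abs D$. Then all reduced diagrams satisfy $\abs{\partial D}\geq(\alpha-\eps/2)\abs D$, and the group is hyperbolic. If no relator is a single letter, the presentation is aspherical.
\end{lem}

\begin{proof}
Apply (A) with $K=300\ell/\eps$. This gives the first assumption of (B) with $c=\eps/(3\cdot10^6\ell)$. Then apply (B) with $K=\ell^6$.

A reduced spherical diagram would have at least two vertices. Its cyclic covers branched over these, slit along an edge, would be arbitrarily large reduced diagrams of boundary length $2$. So there is none, and this implies asphericity~\cite{Ger87}.
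\end{proof}

The lower bounds of Theorem~\ref{main} follow. For $\beta>\Lambda^2$, combine Proposition~\ref{crude} with Lemma~\ref{global}. For $\beta\leq\Lambda^2$, use Proposition~\ref{fine} instead: since $N/N_c\to0$, Lemma~\ref{obstr} shows that w.o.p.\ there is no obstruction.

\section*{Sharpness and the critical number of relators}

We return to the original model, finish the proof of Theorem~\ref{main}, and prove Theorem~\ref{threshold}.

\paragraph{Extremal diagrams, and collapse above $N_c$.}
As in~\cite{LP18}, we use the second moment method on diagrams of squared logarithmic size.

\begin{prop}\label{exist}
Let $\eps>0$, $-1\leq\beta\leq\Lambda^2$ and $n=2\lceil\Lambda^2\rceil$. Let $g$ be a positive integer with $(\beta+\eps)n/2\leq g\leq\Lambda^5$. W.o.p.\ there is a reduced diagram with $n$ faces and boundary length $2g$. If $g=1$, its boundary word can be prescribed to be $ab^{-1}$, for any distinct letters $a,b$.
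\end{prop}

\begin{proof}
A \emph{shape} is a trivalent map on the oriented sphere with $n$ numbered faces, each with a starting point and a direction. Its edge lengths are integers at least $\sqrt\ell$. Its perimeters are less than $\ell$ and have the parity of $\ell$. In each shape, choose one edge and slit it open along $g$ units in its middle. Let $X$ count the pairs $(S,I)$, where $S$ is a shape and $I$ is a set of $n$ indices whose relators, taken in order, make $S$ a van Kampen diagram. Such a diagram is reduced, since w.o.p.\ no two relators agree up to rotation and inversion and none is a proper power.

As $n$ is even, a proportion $2^{1-n}$ of the lattice points in any cube of side $2$ give perimeters of the right parity. Lengthening all edges by $\sqrt\ell+O(1)$ changes the perimeters by $o(\ell)$. So by~\eqref{volume}, the number of shapes is at least
\[
\bigl((1-o(1))\ell\bigr)^{4n-6}(n-3)!\,[y^{2n-6}]\bigl(I_1(y)/y\bigr)^n=\ell^{4n-6}\,n!\,(\kappa+o(1))^n .
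\]
The last equality is the local limit theorem, applied at the $y$ which defines $\kappa$.

The slit multiplies the number~\eqref{labellings} of labellings by at least $q^g/C$. This remains true if $g=1$ and its two letters are prescribed. All labellings of a shape occur with the same probability $\prod(\rho/N)q^{-b_i/2}$. Hence
\[
\E X\geq\ell^{-6}\,q^{\,g-\beta n/2-o(n)},
\]
which exceeds every power of $\ell$. Pairs with disjoint index sets are independent. By Chebyshev's inequality it suffices to show that, given that $(S,I)$ occurs, the expected number of occurring pairs $(S',I')$ with $I'\cap I\neq\emptyset$ is $\ell^{O(1)}$. Note that there are $\ell^{O(n)}$ shapes.

Suppose first that $I'\neq I$. Some edge of $S'$ separates a face indexed in $I$ from a new face. So if the new faces have total perimeter $B$, at most $B/2-\sqrt\ell/2+2g$ letters remain to be chosen. Since $\rho\leq1$, these pairs contribute at most $\ell^{O(n)}q^{-\sqrt\ell/2+2g}=o(1)$.

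Now suppose that $I'=I$. The labelling of $S$ is uniform. Outside an event of probability $\ell^{O(n)}q^{-\ell^{1/3}/2}$, which contributes $o(1)$, distinct paths of length $\lceil\ell^{1/3}\rceil$ within arcs of $S$ carry distinct words. Then each unslit edge of $S'$ agrees with an internal arc of $S$ along such a path. Its ends are trivalent, so it is the maximal extension of this common subword, and the arc determines it. There are $3n-7$ such edges and $3n-5$ such arcs. Including the slit edge, this leaves $\ell^{O(1)}$ choices for $S'$.
\end{proof}

For $0\leq\beta\leq\Lambda^2$, taking $g=\lceil(\beta+\eps)n/2\rceil$ gives a reduced diagram with $\abs{\partial D}\leq(\beta+2\eps)\abs D$. For larger $\beta$ a single face is enough. Indeed, the number of relators of a length $b\leq\ell$ of the right parity is binomial with mean of order $\rho q^{b/2}$. So w.o.p.\ some relator has length at most $\beta+9\log_q\ell$. This completes the proof of Theorem~\ref{main}.

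For Theorem~\ref{threshold}(iii), adding relators only helps, so we may assume that $\beta$ tends to a constant in $(-1,0)$. Proposition~\ref{exist} then applies with $g=1$. All generators and their inverses are equal in the group, which thus has order at most two.

\paragraph{Infinite groups below $N_c$.}
The group of an aspherical presentation is torsion-free, and its Euler characteristic is $1-m$ plus the number of relators. With more than $m$ relators it is therefore infinite. W.o.p.\ no relator is a single letter, so Lemma~\ref{global} gives Theorem~\ref{threshold}(i). (If $N\leq m$, add relators to get an infinite quotient.)

For (ii) we may assume that $\eps N_c\leq N\leq(1-\eps)N_c$. Obstructions may now occur, and we remove them by passing to a quotient. Let $\mathcal F$ be a maximal family of obstructions with disjoint sets of relators. For a set $E$ of edges of $\mathcal F$, let $R_E$ consist of the relators not used in $\mathcal F$ and the cyclic reductions of the words on the edges in $E$.

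\begin{lem}\label{quotient}
W.o.p.\ the presentation with relators $R_E$ is aspherical, for all $\mathcal F$ and $E$.
\end{lem}

\begin{proof}
By Lemma~\ref{obstr}, the total number of faces of obstructions has bounded expectation. So it is enough to treat families with at most $A$ faces, for each fixed $A$. There are then finitely many underlying graphs. One with $t$ faces has at most $3t$ edges, and each choice of lengths contributes $O((\rho\ell)^t)=O(\ell^{-3t})$ to the expected number of families. Hence this expectation is bounded, and w.o.p.\ no family has a circle or an edge shorter than $\sqrt\ell$.

Fix the graph, the lengths, the starting points and directions, and the indices of the relators, and condition on this family occurring. It suffices to show that, with conditional probability $1-o(1)$, either the other relators contain an obstruction or $R_E$ is aspherical.

The other relators are unaffected by the conditioning. By~\eqref{labellings}, the law of the edge words has bounded density with respect to that of independent uniform reduced words. So we may take the edge words to be independent and uniform. The cyclic reduction of each then equals $w$ with probability at most $q^{-\sqrt\ell/2-\abs w/2}\leq q^{-\sqrt\ell/3}p(w)$. Thus $R_E$ is admissible, and the count in Lemma~\ref{obstr} shows that w.o.p.\ no obstruction uses an edge word. Proposition~\ref{fine} and Lemma~\ref{global} conclude.
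\end{proof}

If $E$ contains all edges, the relators used in $\mathcal F$ are consequences of $R_E$. So the random group has an infinite quotient.

\paragraph{Tori.}
It remains to find $\Z^2$. Take the torus made of one hexagon, with three edges $a,b,c$, and insert a two-sided face in the middle of $a$. This is a trivalent map with two faces and six edges. Let $X$ count its occurrences with all edges longer than $\sqrt\ell$. Then $\E X$ has order $(\rho\ell)^2\ell^6$, which is bounded below. The overlap estimates of Proposition~\ref{exist} apply. As there is no slit, only $O(1)$ shapes remain in the case $I'=I$. So $\E X^2\leq(\E X)^2+O(\E X)$, and such a torus occurs with probability bounded away from $0$.

The torus gives commuting elements $x,y$ of the group, where $x$ runs once through $b$ and avoids $c$, and $y$ does the opposite. Include the torus in a maximal family $\mathcal F$, and let $E$ contain all edges except $b$. The relators used in $\mathcal F$ are still consequences of $R_E$. So $R_E$ presents a torsion-free quotient, in which $x$ maps to $b$ and $y$ maps to $1$.

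In this quotient $b\neq1$. Otherwise $R_E$ and $R_{E\cup\{b\}}$ would be aspherical presentations of one group with different Euler characteristics. Hence $x^iy^j=1$ forces $i=0$, and by symmetry $j=0$. So $x$ and $y$ generate $\Z^2$, and Theorem~\ref{threshold} is proved.

\end{document}
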